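\documentclass[11pt]{article}
\usepackage{amsmath, amsthm, amssymb}

\newcommand{\E}{\mathbf{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\epsilon}
\newcommand{\vbl}{{\rm vbl}}
\newcommand{\sm}{\setminus}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Pessimistic Estimators for the Lov\'{a}sz Local Lemma,
with Essentially No Loss}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Lov\'{a}sz Local Lemma shows that bad events of probability $p$ and
dependency $d$ can all be avoided if $ep(d+1) \leq 1$. The randomized
algorithm of Moser \& Tardos (\textit{J.\ ACM, 57 (2010)}) matches this bound,
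but the known deterministic polynomial-time algorithms need either constant
$d$ or a condition such as $epd^{1+\Omega(1)} \leq 1$. We give a deterministic
polynomial-time algorithm for $ep(d+1) \leq 1 - \eps$, and more generally for
Shearer's criterion with multiplicative slack $\eps$. The slack may be any
inverse polylogarithm of the input size. We assume the usual access to
conditional probabilities, and no bound on the dependency or on the number of
variables per event. If each event has polylogarithmically many variables,
the condition $ep(d+1) \leq 1$ itself suffices. In particular, for all $k$ we
satisfy any $k$-CNF formula in which each clause meets at most $2^k/e - 1$
others. The algorithm is an instance of the \textit{method of pessimistic
estimators}: it fixes the variables one at a time and never revises a choice.
Up to the vanishing slack, this answers a question of Srinivasan
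(\textit{SIAM J.\ Computing, 36 (2006)}). To evaluate the estimator, we show
how to approximate the independence polynomial of an arbitrary graph in
deterministic polynomial time, at inverse-polylogarithmic distance from the
boundary of Shearer's region.
\end{abstract}

\section{Introduction}
\label{sec:intro}
The Lov\'{a}sz Local Lemma (LLL) proves that a family of ``bad'' events can be
avoided when each of them is unlikely and interacts with few of the others.
Its symmetric form is as follows.

\begin{lemma}
\label{lemma:lll}
{\rm \textbf{(\cite{el})}}
Suppose each of the events $E_1, \ldots, E_m$ has probability at most $p$, and
is mutually independent of all the others with at most $d$ exceptions. If
$ep(d+1) \leq 1$, then with positive probability no $E_i$ occurs.
\end{lemma}

This positive probability is typically exponentially small, so the lemma does
not by itself yield an algorithm. The first algorithms, starting with Beck's
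\cite{beck}, replaced $d$ in the hypothesis by a larger power of $d$.
Srinivasan \cite{srin} avoided such a loss for covering integer programs by
extending Raghavan's method of pessimistic estimators \cite{rag}. He asked
whether the LLL as a whole has an algorithmic version with essentially no
loss, and specifically whether pessimistic estimators can provide one by
fixing the random choices in turn.

For \textit{randomized} algorithms, the first question was settled by Moser \&
Tardos \cite{mt}. Their resampling algorithm works whenever the events are
determined by independent variables, and it is efficient up to the criterion
of Shearer \cite{shearer,ks}, which is the best possible one in terms of the
probabilities and the dependency graph. For \textit{deterministic}
algorithms, a loss in the power of $d$ has persisted. Unless $d$ is a
constant, the best known algorithms \cite{cgh,harris} need
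$ep(d+1)^{1+\eps} \leq 1$, and the exponent of their running time is
proportional to $1/\eps$. We remove this loss, and we do so by the method that
Srinivasan proposed.

Our starting point is an observation of Harvey, Srivastava \& Vondr\'{a}k
\cite{hsv}: Shearer's polynomial is a pessimistic estimator for the LLL. It is
a hard one to use. As variables get fixed, the point at which the polynomial
must be evaluated can come very close to a zero, and the algorithm of
\cite{hsv} takes subexponential time. We need two ideas to get around this.

The first is to truncate the estimator and to let the algorithm choose the
\textit{order} of the variables. The logarithmic derivative of Shearer's
polynomial is a sum of non-negative terms indexed by trees. Our estimator
$\Psi$ is this sum, with all trees beyond a polylogarithmic size damped. After
damping, it is no longer clear that every variable can be fixed without
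increasing $\Psi$. We show that a variable can be so fixed if it belongs to an
event whose trees are small on average. If there is no such event, then the
average tree is large, and scaling all weights down slightly decreases $\Psi$
at a high rate. Since $\Psi$ only has to fall by a polynomial factor, all
these scalings together use up very little of the slack.

The second idea is a way to compute $\Psi$. There are far too many trees of
size $(\log m)^{O(1)}$ to list. We show that an algorithm which sums the trees
of size at most $B$ yields one which sums the trees of size at most about
$B\sqrt{\log m}$. The first algorithm is used to compute a positive
semidefinite kernel on the states of the usual tree recursion. The kernel lets
us keep only polynomially many states at each depth, and recover the values of
the others by least squares. A constant number of such steps reaches any
polylogarithmic size.

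Thus, this work has three contributions. (a) The LLL, up to Shearer's
criterion, can be made constructive in deterministic polynomial time at the
price of a $1 + o(1)$ factor in the probabilities. (b) For $k$-SAT, hypergraph
two-coloring and all other problems of polylogarithmic arity,
Lemma~\ref{lemma:lll} can be matched exactly. (c) Shearer's polynomial can be
approximated in deterministic polynomial time on all graphs, with vanishing
slack.

The results are stated and compared with earlier work in
\S~\ref{sec:results}. The properties of Shearer's polynomial that we need are
collected in \S~\ref{sec:trees}. The estimator and the algorithm appear in
\S~\ref{sec:estimator}, and \S~\ref{sec:eval} shows how to evaluate the
estimator. Some open problems are listed in \S~\ref{sec:concl}.

\section{Our Results and Related Work}
\label{sec:results}
Let $[m] \doteq \{1, \ldots, m\}$. Inequalities between vectors are meant
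coordinate-wise. For a vector $x$ indexed by $[m]$ and $U \subseteq [m]$, let
$x \sm U$ be $x$ with its coordinates in $U$ set to zero. We use the standard
model for deterministic versions of the LLL \cite{mt,cgh}.

\begin{definition}
\label{defn:instance}
\textbf{(LLL instances)}
An instance consists of independent random variables $X_1, \ldots, X_n$ with
explicitly listed finite supports, and events $E_1, \ldots, E_m$. Each $E_i$
is determined by a given set $\vbl(i)$ of variables, whose size is the
\textup{arity} of $E_i$. Two distinct events are adjacent in the
\textup{dependency graph} if they share a variable. We let $\Gamma(i)$ consist
of $i$ and its neighbors, and let $d$ be the maximum degree. The instance has
\textup{size at most $N$} if $n$, $m$ and the sizes of the supports are at
most $N$, and if the probability of any $E_i$ given any partial assignment can
be computed in time $N^{O(1)}$. An assignment is \textup{good} if no $E_i$
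holds.
\end{definition}

\begin{definition}
\label{defn:shearer}
\textbf{(Shearer's polynomial and region)}
For a graph on $[m]$, let
\[ q(x) \doteq \sum_{I \text{ independent}} ~\prod_{i \in I} (-x_i),
\qquad
r_i(x) \doteq \frac{x_i \, q(x \sm \Gamma(i))}{q(x)}. \]
Shearer's region $\cS$ is the set of all $x \geq 0$ such that $q(x \sm U) > 0$
for every $U \subseteq [m]$. We write $r_i^{[\ell]}$ for the homogeneous part
of degree $\ell$ in the Taylor series of $r_i$ at the origin.
\end{definition}

Shearer \cite{shearer} showed that a good assignment exists if the vector of
probabilities lies in $\cS$. Our main result finds one.

\begin{theorem}
\label{theorem:main}
Fix any constant $c \geq 1$, and let $\eps = (\ln N)^{-c}$. Consider an
instance of size at most $N$ for which there is a vector $p$ with
\[ p_i \geq \max\{\Pr(E_i), 1/N\} \mbox{ for all $i$}, \qquad
(1 + \eps) p \in \cS. \]
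Then a good assignment can be found deterministically in time $N^{O(1)}$. The
algorithm does not need to know $p$, and it assigns each variable exactly
once.
\end{theorem}

The exponent depends on $c$, but not on the dependency, the arities or the
supports. The region $\cS$ contains every vector that satisfies the asymmetric
LLL or the cluster-expansion criterion (Fact~\ref{fact:known}), so the theorem
covers these criteria too. The lower bound $1/N$ concerns the upper bounds
$p_i$ and not the actual probabilities; the algorithms of \cite{cgh,harris}
have a requirement of the same kind. It disappears in the symmetric case.

\begin{corol}
\label{cor:symmetric}
Fix $c \geq 1$. For an instance of size at most $N$ with $\Pr(E_i) \leq p$ for
all $i$, a good assignment can be found deterministically in time $N^{O(1)}$
in each of the following cases:
\begin{itemize}
\item[(a)] $ep(d+1) \leq 1 - (\ln N)^{-c}$;
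\item[(b)] $ep(d+1) \leq 1$, and either $d$ or the largest arity is at most
$(\ln N)^c$.
\end{itemize}
In particular, one can satisfy any $k$-CNF formula in which each clause shares
variables with at most $2^k/e - 1$ others, and two-color any $k$-uniform
hypergraph in which each edge meets at most $2^{k-1}/e - 1$ others, in
deterministic polynomial time with an exponent independent of $k$.
\end{corol}

Here every clause has $k$ distinct variables. The bound for formulas is
asymptotically best possible: Gebauer, Szab\'{o} \& Tardos \cite{gst}
constructed unsatisfiable ones with $d = (1 + o(1)) 2^k/e$. The computational
ingredient of Theorem~\ref{theorem:main} is the following.

\begin{theorem}
\label{theorem:coef}
Fix $c \geq 0$. Suppose we are given a graph on $m \leq N$ vertices, a vector
$x \in \cS$, and a complex vector $\zeta$ with $|\zeta_j| \leq x_j$ for all
$j$, where all numbers are rational with at most $N$ bits. Then the values
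$r_i^{[\ell]}(\zeta)$, for all $i \in [m]$ and $\ell \leq (\ln N)^c$, can be
computed deterministically to within $1/N$ in time $N^{O(1)}$.
\end{theorem}

\begin{corol}
\label{cor:count}
Let $c \geq 1$. If moreover $(1 + (\ln N)^{-c}) |\zeta_j| \leq x_j$ for all
$j$, then $q(\zeta)$ can be computed deterministically with relative error
$1/N$ in time $N^{O(1)}$.
\end{corol}

\subsection{Improvements achieved}
\label{sec:improvements}
Moser \& Tardos \cite{mt} derandomized their algorithm for constant
multiplicative slack and constant $d$. Chandrasekaran, Goyal \& Haeupler
\cite{cgh} allowed unbounded $d$ by moving the slack into the exponent. Harris
\cite{harris} extended this to Shearer's criterion, under the hypothesis
$(p_i^{1 - \eps})_{i} \in \cS$ for a constant $\eps > 0$. These algorithms
enumerate witness structures, and with only a constant multiplicative slack
they take time $N^{O(\log d)}$. For $k$-SAT, they run in polynomial time when
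$d \leq 2^{(1 - \Omega(1))k}$. The gap between the two kinds of slack was
recently raised again, in the setting of bounded arithmetic, by Mishra \&
Tsintsilidas \cite{mits}. Theorem~\ref{theorem:main} closes the algorithmic
gap. Unlike the algorithms just mentioned, ours is not known to parallelize,
and its exponent, which we have not tried to optimize, is very large.

The closest predecessor of our algorithm is that of \cite{hsv}, which also
fixes the variables in turn. With slack $\eps$ it takes time
$(nm/\eps)^{O(\sqrt{n/\eps} \, \log d)}$.

As for counting, $q$ can be approximated with slack $\eps$ in time
$(N/\eps)^{O(\log d / \sqrt{\eps})}$ \cite{hsv}; see also Patel \& Regts
\cite{pr}. Yin \& Zhang \cite{yz} recently removed the dependence on $d$ for
the hard-core model and other spin systems, at constant slack. They compress a
tree recursion by deterministic sampling, measure the error in $L^2$ under a
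Markov chain on histories, and then extrapolate. Our \S~\ref{sec:eval} has the
same three features. Constant slack corresponds to coefficients of order
$O(\log N)$, whereas our estimator needs a much higher power of $\log N$ even
when $\eps$ is a constant. The bootstrapping that reaches these orders is the
new part of Theorem~\ref{theorem:coef}.

We also borrow the following ideas. The tree recursion is that of Shearer,
Scott \& Sokal, and Weitz \cite{shearer,ss,weitz}. Working with a few Taylor
coefficients of a logarithm is Barvinok's method \cite{barv}; such
coefficients are used for rounding in \cite{aoss}. We absorb second-order
errors by a slightly concave function of the probabilities. This is a
vanishing version of the exponent slack of \cite{cgh,harris}, and is similar
in spirit to the auxiliary terms in recent potentials for the Kadison--Singer
problem \cite{ej}. Lemma~\ref{lemma:compress} combines Maurey's sampling
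argument \cite{pisier} with kernel ridge regression, and we apply it in the
manner of fitted value iteration \cite{ms}.

\section{Shearer's Polynomial and its Tree Expansion}
\label{sec:trees}
We use two known results.

\begin{fact}
\label{fact:known}
Let $x \geq 0$.
\begin{itemize}
\item[(a)] {\rm \textbf{(\cite[Theorem 2.10]{ss})}} We have $x \in \cS$ if and
only if $q$ has no zero in the polydisc $\{\zeta : |\zeta_j| \leq x_j\}$, if
and only if the Taylor series of $\ln q$ converges absolutely at $x$. In
particular, $\cS$ is closed under decreasing coordinates.
\item[(b)] {\rm \textbf{(\cite{fp,bfps})}} If there are $\mu_j > 0$ such that
$x_i \sum_{I} \prod_{j \in I} \mu_j \leq \mu_i$ for all $i$, where $I$ ranges
over the independent subsets of $\Gamma(i)$, then $x \in \cS$.
\end{itemize}
\end{fact}

For formal power series, $f \preceq g$ means that $g - f$ has non-negative
coefficients. Let $Df \doteq \sum_{\ell} \ell f^{[\ell]}$; the operator $D$
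obeys the product and chain rules. Since
$r_i = -x_i \, \partial (\ln q) / \partial x_i$, we have
\begin{equation}
\label{eqn:log}
\sum_{i} r_i = -D \ln q.
\end{equation}
Let $K$ be a clique, and let $r_K \doteq \sum_{j \in K} r_j$. An independent
set has at most one vertex in $K$, so
\begin{equation}
\label{eqn:clique}
q(x) = q(x \sm K) - \sum_{j \in K} x_j \, q(x \sm \Gamma(j)),
\qquad \mbox{and hence} \qquad
1 + r_K(x) = \frac{q(x \sm K)}{q(x)}.
\end{equation}
Let $\Gamma(i,j) \doteq \{j' \in \Gamma(i) : j' < j\}$. Deleting the vertices
of $\Gamma(i)$ in increasing order, and using (\ref{eqn:clique}) with
$|K| = 1$ each time, gives
\begin{equation}
\label{eqn:rec}
r_i(x) = x_i \prod_{j \in \Gamma(i)} \bigl(1 + r_j(x \sm \Gamma(i,j))\bigr).
\end{equation}

\begin{definition}
\label{defn:trees}
\textbf{(Admissible trees)}
A finite rooted tree with labels in $[m]$ is \textup{admissible} if the
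following holds at every node, say with label $i$. The children have distinct
labels in $\Gamma(i)$, and no label in $\Gamma(i,j)$ occurs in the subtree of
a child labeled $j$. The weight $x^T$ of a tree $T$ is the product, over its
nodes, of the coordinate of $x$ given by the node's label.
\end{definition}

By (\ref{eqn:rec}) and induction on $\ell$, the polynomial $r_i^{[\ell]}(x)$
is the total weight of the admissible trees with $\ell$ nodes and root label
$i$. Note that any connected part of an admissible tree is admissible. It
follows that $r_i$ and $-\ln q$ have non-negative coefficients, and that
$x \geq 0$ lies in $\cS$ exactly when all the series $r_i(x)$ converge.

For $U \subseteq U'$, the ratio $q(x \sm U')/q(x \sm U)$ is a product of
factors of the form $1 + r_j(x \sm U'')$, so its coefficients are non-negative
as well. Given a clique $K$, the same therefore holds for
\[ A_j \doteq \frac{x_j \, q(x \sm \Gamma(j))}{q(x \sm K)} ~~(j \in K)
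\qquad \mbox{and} \qquad A \doteq \sum_{j \in K} A_j. \]
By (\ref{eqn:clique}),
\begin{equation}
\label{eqn:A}
1 + r_K = \frac{1}{1 - A}, \qquad r_j = A_j (1 + r_K).
\end{equation}
Thus $r_K = A/(1-A)$, $D \ln(1 + r_K) = DA/(1-A)$ and $Dr_K = DA/(1-A)^2$.
Since $A \preceq DA$, we get
\begin{equation}
\label{eqn:chain}
A \preceq r_K \preceq D \ln(1 + r_K) \preceq D r_K, \qquad
r_K (1 + r_K) \preceq D r_K.
\end{equation}

The next lemma quantifies the effect of slack. We will often use the bound
$(Df)(e^{-\delta} x) \leq f(x)/\delta$, which holds for $f \succeq 0$ and
$x \geq 0$ because $\ell e^{-\delta \ell} \leq 1/\delta$.

\begin{lemma}
\label{lemma:slack}
Let $x \in \cS$, $x_i > 0$, $0 < \delta \leq 1$ and $\ell \geq 1$. Then
\begin{itemize}
\item[(a)] $r_i(e^{-\delta} x) \leq 1/\delta$ and
$r_i^{[\ell]}(x) \leq e \ell$;
\item[(b)] $\sum_{j \in \Gamma(i)} r_j(e^{-2\delta} x) \leq
\delta^{-1} \ln(e/(\delta x_i))$;
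\item[(c)] $r_i^{[\ell]}(x) \leq e^2 \ell \, x_i^{1/(2\ell)}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $y = e^{-\delta} x$. Raising $y_i$ to $x_i$ multiplies $q(y)$ by
$1 - (e^{\delta} - 1) r_i(y)$, and the result is still positive. This gives
the first bound of (a), and the choice $\delta = 1/\ell$ gives the second.

The series $F(x) \doteq \ln(r_i(x)/x_i) = \ln q(x \sm \Gamma(i)) - \ln q(x)$
consists of those terms of $-\ln q$ that involve a variable from $\Gamma(i)$.
Hence $\sum_{j \in \Gamma(i)} r_j \preceq DF$. By (a),
$F(y) \leq \ln(1/(\delta y_i))$, and (b) follows. Since $F$ has no constant
term, we also have $F(e^{-\delta} y) \leq e^{-\delta} F(y)$. As
$y_i \leq x_i < 1$ and $1 - e^{-\delta} \geq \delta/2$,
\[ r_i(e^{-2\delta} x) \leq y_i (\delta y_i)^{-e^{-\delta}}
\leq x_i^{\delta/2}/\delta. \]
Taking $\delta = 1/\ell$ gives (c).
\end{proof}

Conversely, a bound on the small trees certifies that a point is nearly in
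$\cS$. This plays the role of the ``range lemmas'' of \cite{mt,cgh}.

\begin{lemma}
\label{lemma:finite}
Let $x \geq 0$, $C \geq 1$, and let $L \geq 2$ be even. Suppose
$\sum_{\ell \leq L} r_i^{[\ell]}(x) \leq C x_i$ for all $i$. Then
$e^{-\delta} x \in \cS$ for every $\delta > 2 \ln(4LC)/L$.
\end{lemma}

\begin{proof}
Let $s = L/2$. Take an admissible tree $T$ with $\ell$ nodes, root label $i$
and positive weight, and cut it into pieces as follows. While at least $s$
edges remain, pick a deepest node $w$ whose subtree has at least $s$ edges.
Each branch at $w$ (the subtree of a child, with the edge to $w$) has at most
$s$ edges. So some set of branches has between $s$ and $2s-1$ edges in all.
These branches together with $w$ form a piece, and we remove the branches.
What is left at the end is the root piece. There are $t \leq \ell/s$ other
pieces, and every piece is an admissible tree with at most $L$ nodes.

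Let the parent of a non-root piece with root $w$ be the piece that contains
the edge above $w$, or the root piece if there is no such edge. Then $T$ is
determined by an ordered rooted tree on $t+1$ vertices (at most $4^t$
choices), by the position at which each piece hangs from its parent (at most
$L^t$ choices), and by the pieces themselves. Also, $x^T / x_i$ is the
product, over the pieces, of the weights of their non-root nodes. Fix the
first two choices and sum over the pieces, starting from the leaves. The root
label of each piece is dictated by its parent, so each sum contributes a
factor of at most $C$. Therefore
\[ r_i^{[\ell]}(x) \leq x_i \sum_{0 \leq t \leq \ell/s} (4L)^t C^{t+1}
\leq 2 C x_i (4LC)^{\ell/s}, \]
and each series $r_i(e^{-\delta} x)$ converges.
\end{proof}

We can now deduce the two corollaries from the two theorems.

\begin{proof}[Proof of Corollary~\ref{cor:symmetric}]
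Suppose each $\Gamma(i)$ can be partitioned into at most $k$ cliques, where
$k \geq 2$. This holds if $k \geq d + 1$, and also if $k$ is at least the
largest arity. If all $\mu_j$ equal $\mu$, the sum in
Fact~\ref{fact:known}(b) is at most $(1 + \mu(d+1)/k)^k$. Choosing
$\mu(d+1) = k/(k-1)$, we see that $\cS$ contains the constant vector with
entries
\[ \frac{(1 - 1/k)^{k-1}}{d+1} \geq \frac{1 + 1/(2k)}{e(d+1)}. \]
In cases (a) and (b) we may increase $p$ until the hypothesis is tight, and
then apply Theorem~\ref{theorem:main} with $N^2$ and $c+1$ in place of $N$ and
$c$, taking $N$ large. For formulas and hypergraphs, $p$ is $2^{-k}$ and
$2^{1-k}$ respectively. If $mp < 1$, the ordinary method of conditional
expectations applies. Otherwise $k \leq 1 + \log_2 m$, and (b) applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:count}]
By (\ref{eqn:log}), $-\ln q(\zeta) = \sum_{i,\ell} r_i^{[\ell]}(\zeta)/\ell$.
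By Lemma~\ref{lemma:slack}(a), a term of degree $\ell$ has modulus at most
$e (1 + (\ln N)^{-c})^{-\ell}$. So we may stop at degree $O((\ln N)^{c+1})$,
and apply Theorem~\ref{theorem:coef} with $N^4$ and $c+2$ in place of $N$ and
$c$.
\end{proof}

\begin{remark}
\label{remark:precision}
Increasing $N$ only weakens the hypotheses of our two theorems, so from now on
$N$ is large in terms of $c$. Replacing $N$ by a power of $N$, we may use
Theorem~\ref{theorem:coef} with any inverse-polynomial accuracy. To use it at
an irrational point of $\cS$, round the coordinates down with a small
inverse-polynomial relative error. The point stays in $\cS$, and the relative
error in $r_i^{[\ell]}$ is at most $\ell$ times as large.
\end{remark}

\section{A Pessimistic Estimator for the LLL}
\label{sec:estimator}
This section proves Theorem~\ref{theorem:main}, assuming
Theorem~\ref{theorem:coef}. We define the estimator in \S~\ref{sec:prelims},
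show when a variable can be fixed safely in \S~\ref{sec:step}, and give the
algorithm in \S~\ref{sec:alg}.

\subsection{Preliminaries}
\label{sec:prelims}
Set
\begin{equation}
\label{eqn:params}
\gamma = \frac{\eps}{20 \ln N}, \qquad \kappa = \frac{100 \ln N}{\eps},
\qquad R = 7 \kappa^2, \qquad \theta = \frac{\gamma}{32 R^6},
\end{equation}
and let $L$ be an even integer with $21 \ln N \leq \theta L \leq 22 \ln N$.
All these numbers and their inverses are at most $(\ln N)^{O(1)}$. Our damping
factor is
\[ \phi(\ell) \doteq \min\{1, e^{\theta(L - \ell)}\}. \]
It satisfies $\phi(0) = 1$ and
\begin{equation}
\label{eqn:phi}
\phi(\ell) e^{-\theta s} \leq \phi(\ell + s) \leq \phi(\ell) \phi(s)
\qquad (\ell, s \geq 0).
\end{equation}
For a real power series $f = \sum_{\ell} f_{\ell} z^{\ell}$ in one variable,
define
\[ \|f\| \doteq \sum_{\ell} \phi(\ell) |f_{\ell}|, \qquad
\cL[f] \doteq \sum_{\ell} \phi(\ell) f_{\ell}, \qquad
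\hat{f} \doteq f(e^{-\theta}). \]
By (\ref{eqn:phi}), $\|fg\| \leq \|f\| \, \|g\|$ and $|\hat{f}| \leq \|f\|$.
The functional $\cL$ is nearly multiplicative, in the following sense.

\begin{lemma}
\label{lemma:mult}
If $\|f\|$ and $\|Dg\|$ are finite, then
$|\cL[fg] - \cL[f] \, \hat{g}| \leq \theta \, \|f\| \, \|Dg\|$. If
$f, g \succeq 0$ have finite norms, then $\cL[fg] \geq \cL[f] \, \hat{g}$.
\end{lemma}

\begin{proof}
The coefficient of $f_{\ell} g_s$ in $\cL[fg] - \cL[f] \, \hat{g}$ is
$\phi(\ell+s) - \phi(\ell) e^{-\theta s}$. By (\ref{eqn:phi}) it is
non-negative. Since $\phi(s) \leq 1$, it is at most
$\phi(\ell) \phi(s) (1 - e^{-\theta s}) \leq \theta s \, \phi(\ell) \phi(s)$.
\end{proof}

Given a vector $x \geq 0$, we regard $r_i$ as the series $z \mapsto r_i(zx)$,
and likewise for the other series of \S~\ref{sec:trees}. Then $D$ acts as
$z \, d/dz$.

\begin{definition}
\label{defn:psi}
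\textbf{(The estimator $\Psi$)}
For $x \geq 0$ and a clique $K$, let
\[ \rho_i \doteq \cL[r_i], \qquad \nu_i \doteq \cL[D r_i], \qquad
\nu_K \doteq \sum_{j \in K} \nu_j, \qquad
\Psi(x) \doteq \sum_{i \in [m]} \rho_i. \]
Call $x$ \textup{controlled} if $\Psi(x) \leq N^2$ and every nonzero
coordinate of $x$ is at least $N^{-2}$.
\end{definition}

Note that $\Psi$ is nondecreasing in each coordinate, and that
$\nu_i \geq \rho_i \geq x_i$. The ratio $\nu_i/\rho_i$ is the average size of
a tree with root label $i$ under the damped weights.

\begin{lemma}
\label{lemma:controlled}
Let $x$ be controlled and nonzero, and let $\eta \doteq N^{-26}$.
\begin{itemize}
\item[(a)] We have $e^{-\theta/2} x \in \cS$. All $\nu_i$ are finite, and the
$\rho_i$ and $\nu_i$ can be computed to within factors $e^{\pm \eta}$ in time
$N^{O(1)}$.
\item[(b)] If $\nu_i \geq \kappa \rho_i/3$ for all $i$, then
$\Psi(e^{-2\eta} x) \leq e^{-\kappa \eta/2} \, \Psi(x)$.
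\end{itemize}
\end{lemma}

\begin{proof}
(a) Lemma~\ref{lemma:finite} applies with $C = N^4$, and
$\theta L > 4 \ln(4LN^4)$. So $x^* \doteq e^{-\theta/2} x$ lies in $\cS$. We
have
\begin{equation}
\label{eqn:tail}
\phi(\ell) \, r_i^{[\ell]}(x) =
\phi(\ell) e^{\theta \ell/2} \, r_i^{[\ell]}(x^*), \qquad
\phi(\ell) e^{\theta \ell/2} \leq N^{22} e^{-\theta \ell/2},
\end{equation}
and $r_i^{[\ell]}(x^*) \leq e \ell$ by Lemma~\ref{lemma:slack}(a). Hence the
terms with $\ell > 6L$ contribute at most $N^{-40}$ to $\rho_i$ and to
$\nu_i$. The other terms are supplied by Theorem~\ref{theorem:coef}, applied
at $x^*$ with accuracy $N^{-60}$. This suffices, because $\rho_i$ and $\nu_i$
vanish if $x_i = 0$ and are at least $N^{-2}$ otherwise.

(b) The same bounds give
$\sum_{i,\ell} \ell^2 \phi(\ell) r_i^{[\ell]}(x) \leq N^{24}$. Using
$e^{-2\eta\ell} \leq 1 - 2\eta\ell + 2\eta^2\ell^2$ and
$\Psi(x) \geq N^{-2}$, we obtain
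\[ \Psi(e^{-2\eta} x) \leq \Psi(x) - 2\eta \sum_i \nu_i + 2 \eta^2 N^{24}
\leq \Bigl(1 - \frac{2\kappa\eta}{3} + 2\eta\Bigr) \Psi(x)
\leq \Bigl(1 - \frac{\kappa\eta}{2}\Bigr) \Psi(x). \qedhere \]
\end{proof}

\subsection{Fixing one variable}
\label{sec:step}
The events that contain a given variable form a clique. We first show that if
the trees of an event are small on average, then $\nu_K$ is small for every
clique $K$ through that event.

\begin{lemma}
\label{lemma:light}
Let $x$ be controlled, and suppose $x_i > 0$ and $\nu_i \leq \kappa \rho_i$.
Then $1 + \nu_K \leq R$ for every clique $K$ containing $i$.
\end{lemma}

\begin{proof}
Lemma~\ref{lemma:mult} with $f = 1$ gives
$\hat{r}_i \geq \rho_i - \theta \nu_i \geq \rho_i/2$. By (\ref{eqn:A}),
$D r_i \succeq A_i \, D r_K$. So the second part of Lemma~\ref{lemma:mult}
gives
\[ \kappa \rho_i \geq \nu_i \geq \nu_K \hat{A}_i
= \frac{\nu_K \, \hat{r}_i}{1 + \hat{r}_K}, \]
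whence $\nu_K \leq 2\kappa (1 + \hat{r}_K)$. On the other hand,
(\ref{eqn:chain}) gives $\nu_K \geq \hat{r}_K (1 + \hat{r}_K)$. Therefore
$\hat{r}_K \leq 2\kappa$, and
$1 + \nu_K \leq 1 + 2\kappa(1 + 2\kappa) \leq R$.
\end{proof}

The next lemma is the heart of the argument. On such a clique, a single
\textit{linear} inequality ensures that $\Psi$ does not increase, however
large the individual changes are.

\begin{lemma}
\label{lemma:step}
Let $x$ be controlled, and let $K$ be a clique with $1 + \nu_K \leq R$.
Suppose the numbers $Y_j \geq 0$ satisfy
$\sum_{j \in K} \nu_j Y_j \leq \nu_K$. Let $x'$ be obtained from $x$ by
multiplying $x_j$ by $Y_j^{1/(1+\gamma)}$ for each $j \in K$. Then
$\Psi(x') \leq \Psi(x)$.
\end{lemma}

\begin{proof}
All sums over $j$ range over $K$. Write $Y_j = (1 + \Delta_j)^{1+\gamma}$ with
$\Delta_j \geq -1$, and let
\[ u \doteq \sum_j \Delta_j r_j, \qquad V \doteq \sum_j |\Delta_j| \nu_j. \]
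Then $\|u\| \leq \|Du\| \leq V$. If $V = 0$ then $x' = x$, so assume $V > 0$.
We first show that
\begin{equation}
\label{eqn:gain}
\cL[Du] = \sum_j \nu_j \Delta_j \leq - \frac{\gamma V^2}{8R}.
\end{equation}
Let $\psi(\Delta) = (1 + \Delta) \ln(1 + \Delta) - \Delta$, with
$\psi(-1) = 1$. Since $\psi(0) = \psi'(0) = 0$, and
$\psi'' \geq 1/(2 + \Delta)$ between $0$ and $\Delta$, we have
$\psi(\Delta) \geq \Delta^2/(2(2 + \Delta))$. From $e^s \geq 1 + s$ we get
$Y_j \geq 1 + (1+\gamma) \Delta_j + \gamma \psi(\Delta_j)$. So the hypothesis
yields
\[ (1 + \gamma) \sum_j \nu_j \Delta_j \leq
-\gamma \sum_j \nu_j \psi(\Delta_j) \leq 0. \]
By the Cauchy--Schwarz inequality,
\[ V^2 \leq \Bigl(\sum_j \nu_j (2 + \Delta_j)\Bigr)
\Bigl(\sum_j \frac{\nu_j \Delta_j^2}{2 + \Delta_j}\Bigr)
\leq 4 \nu_K \sum_j \nu_j \psi(\Delta_j). \]
The last two displays give (\ref{eqn:gain}).

For $t \in [0,1]$ let $x^t = (1-t)x + tx'$, and let $r_K^t$ be the series
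$r_K$ at $x^t$. By (\ref{eqn:clique}), $q(zx^t) = q(zx)(1 - tu)$. Define the
formal series
\begin{equation}
\label{eqn:g}
g_t \doteq \frac{1}{1 - tu} = \frac{1 + r_K^t}{1 + r_K}
= (1 - A)(1 + r_K^t).
\end{equation}
We make three observations.

\smallskip \noindent
\textbf{(i) If $\Psi(x^t) \leq \Psi(x)$, then $\|g_t\| \leq R^2$.} By
(\ref{eqn:log}) and (\ref{eqn:clique}),
$\Psi(x^t) = \Psi(x \sm K) + \cL[D \ln(1 + r_K^t)]$, and the first term is
finite and independent of $t$. Hence, by (\ref{eqn:chain}),
\[ \|r_K^t\| \leq \cL[D \ln(1 + r_K^t)] \leq \cL[D \ln(1 + r_K)]
\leq \nu_K. \]
Also $\|A\| \leq \nu_K$ by (\ref{eqn:chain}). Now use (\ref{eqn:g}).

\smallskip \noindent
\textbf{(ii) If $\|g_t\| \leq R^2$ and $0 \leq t' - t \leq 1/(2R^2V)$, then
$\|g_{t'}\| \leq 2R^2$.} Indeed $g_{t'} = g_t/(1 - (t'-t) u g_t)$, and
$\|(t'-t) u g_t\| \leq 1/2$.

\smallskip \noindent
\textbf{(iii) If $\|g_t\| \leq 2R^2$, then $\Psi(x^t) \leq \Psi(x)$.} We have
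$Dg_t = t g_t^2 \, Du$, so $\|Dg_t\| \leq 4R^4V$. By (\ref{eqn:g}), the series
$r_K^t$ has finite norm and $\hat{g}_t \geq 1/(1 + \hat{r}_K) \geq 1/R$. By
(\ref{eqn:log}), $\Psi(x^t) - \Psi(x) = t \, \cL[g_t \, Du]$. Finally,
Lemma~\ref{lemma:mult}, (\ref{eqn:gain}) and the choice of $\theta$ give
\[ \cL[g_t \, Du] \leq \cL[Du] \, \hat{g}_t + \theta \, \|Du\| \, \|Dg_t\|
\leq V^2 \Bigl(-\frac{\gamma}{8R^2} + 4 \theta R^4\Bigr) = 0. \]

\smallskip
The inequality $\Psi(x^t) \leq \Psi(x)$ holds at $t = 0$. The three
observations carry it to $t = 1$ in finitely many steps.
\end{proof}

\subsection{The algorithm}
\label{sec:alg}
The algorithm maintains a partial assignment, initially empty, and a scale
$\lambda$, initially $e^{\eps/2}$. Let $P_i$ be the probability of $E_i$ given
the current partial assignment, and call $i$ \textit{live} if $P_i > 0$. An
event that is not live never becomes live again. With $\tau \doteq N^{-2}$,
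the current point is
\[ x_i \doteq \lambda \, (P_i + \tau)^{1/(1+\gamma)} \mbox{ if $i$ is live},
\qquad x_i \doteq 0 \mbox{ otherwise}. \]
While there is a live event, we repeat the following round.
\begin{enumerate}
\item For each live $i$, compute $\tilde{\rho}_i$ and $\tilde{\nu}_i$ within
factors $e^{\pm \eta}$ of $\rho_i$ and $\nu_i$.
\item If some live $i$ has $\tilde{\nu}_i \leq \kappa \tilde{\rho}_i/2$, pick
any unassigned variable $X_v \in \vbl(i)$. Let $K$ be the set of live events
that contain $X_v$. Give $X_v$ a value $a$ in its support that minimizes
\[ \sum_{j \in K} \tilde{\nu}_j Z_j(a), \qquad
Z_j(a) \doteq \frac{P_j(a) + \tau}{P_j + \tau}, \]
where $P_j(a)$ is the value of $P_j$ after setting $X_v = a$. If there is no
such $i$, assign nothing, and call the round \textit{idle}.
\item Multiply $\lambda$ by $e^{-2\eta}$.
\end{enumerate}
When no live event is left, the remaining variables get arbitrary values in
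their supports. The resulting assignment is good.

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
We show by induction that at the start of each round,
\begin{equation}
\label{eqn:invariant}
\lambda \geq e^{\eps/4} \qquad \mbox{and} \qquad
\Psi(x) \leq N^2 e^{-\kappa \eta J/2},
\end{equation}
where $J$ is the number of idle rounds so far. This implies that $x$ is
controlled, so the round takes polynomial time by
Lemma~\ref{lemma:controlled}(a). It also bounds the number of rounds by
$1/\eta = N^{26}$, and so proves the theorem.

Initially,
\[ x_i \leq e^{\eps/2} \tau^{-\gamma} (P_i + \tau)
\leq e^{\eps/2} \, e^{\eps/10} \, (1 + 1/N) \, p_i
\leq e^{-\eps/10} (1 + \eps) p_i. \]
So $\Psi(x) \leq \sum_i r_i(x) \leq 10m/\eps \leq N^2$ by
Lemma~\ref{lemma:slack}(a).

Now suppose (\ref{eqn:invariant}) holds at the start of a round. If the round
is idle, then $\nu_i \geq \kappa \rho_i/3$ for all $i$, and
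Lemma~\ref{lemma:controlled}(b) preserves the bound on $\Psi$.

Otherwise, the chosen event has $\nu_i \leq \kappa \rho_i$. It has an
unassigned variable: if not, then $P_i = 1$ and
$x_i \geq \lambda > e^{\theta/2}$, contradicting $e^{-\theta/2} x \in \cS$. By
Lemma~\ref{lemma:light}, $1 + \nu_K \leq R$. Each $Z_j(X_v)$ has mean $1$, so
the chosen value satisfies
$\sum_{j \in K} \tilde{\nu}_j Z_j(a) \leq \sum_{j \in K} \tilde{\nu}_j$. Hence
the numbers $Y_j = e^{-2\eta} Z_j(a)$ satisfy the hypothesis of
Lemma~\ref{lemma:step}. After Step~3, the new point is at most the point $x'$
of that lemma in every coordinate. So $\Psi$ does not increase.

It remains to bound $\lambda$ at the start of the next round, if there is one.
At that time $\lambda \geq 1$ and some event is live, so
$\Psi(x) \geq N^{-2}$. The bound on $\Psi$ then gives
$2 \eta J \leq 16 (\ln N)/\kappa = 0.16 \eps$. At most $n$ rounds are not
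idle. Thus $\ln \lambda \geq \eps/2 - 0.16 \eps - 2 \eta n \geq \eps/4$, as
required.
\end{proof}

\section{Approximating Shearer's Polynomial}
\label{sec:eval}
We prove Theorem~\ref{theorem:coef} for $c = 0, \frac12, 1, \frac32, \ldots$
by induction. The case $c = 0$ is trivial, since
$r_i^{[1]}(\zeta) = \zeta_i$. Assume the theorem for $c$, and let
\[ B = \lfloor (\ln N)^{c} \rfloor, \qquad
B' = \lfloor (\ln N)^{c + 1/2} \rfloor \leq 2B \sqrt{\ln N}. \]
In this section, \textit{computable} means computable in time $N^{O(1)}$ to
any prescribed inverse-polynomial additive accuracy. By the induction
hypothesis and Remark~\ref{remark:precision}, the $r_j^{[\ell]}$ with
$\ell \leq B$ are computable at every point of $\cS$. We must reach degree
$B'$.

The plan is to scale $\zeta$ down by a factor $(\ln N)^{O(1/B)}$, and evaluate
the full series $r_i$ there using (\ref{eqn:rec}). Scaling back magnifies the
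error in degree $B'$ by only $(\ln N)^{O(\sqrt{\ln N})} \leq N$.

\subsection{Preliminaries}
\label{sec:eval-prelims}
First delete from the graph every vertex $j$ with $x_j < N^{-8B'}$. Since
$r_i = -x_i \, \partial(\ln q)/\partial x_i$, the terms of $r_i^{[\ell]}(x)$
that involve $x_j$ sum to at most $\ell \, r_j^{[\ell]}(x)$. By
Lemma~\ref{lemma:slack}(c), the deletions therefore change each
$r_i^{[\ell]}(\zeta)$ with $\ell \leq B'$ by at most
$m e^2 (B')^2 N^{-4} \leq N^{-2}$. (For a deleted $i$ we output $0$.) So
assume that all $x_j \geq N^{-8B'}$. Define
\[ \delta = \frac1B, \qquad \Lambda = 10 B B' \lceil \ln N \rceil, \qquad
t = \frac{1}{6 B^2 \Lambda}, \qquad \beta = t^{1/B}. \]
Pick a rational number $\omega$ with $O(\log N)$ bits such that
$e^{-8\delta} \beta^2 \leq \omega \leq e^{-7\delta} \beta^2$. We use the
following multiples of $x$:
\[ w = e^{-2\delta} x, \qquad y = e^{-4\delta} x, \qquad b = \omega x,
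\qquad b^+ = e^{2\delta} b \leq e^{-\delta} \beta^2 y. \]
By Lemma~\ref{lemma:slack}, for all $i$,
\begin{equation}
\label{eqn:load}
r_i(w) \leq B \qquad \mbox{and} \qquad
\sum_{j \in \Gamma(i)} r_j(w) \leq \Lambda.
\end{equation}

\subsection{A computable majorant}
\label{sec:majorant}
We cut large trees into pieces that we can already sum, and forget the
constraints between different pieces. Let $\xi$ be a vector of indeterminates,
let $r_j^{\leq B} = \sum_{\ell \leq B} r_j^{[\ell]}$, and put
\[ Q_i(\xi) \doteq \xi_i \prod_{j \in \Gamma(i)}
\bigl(1 + r_j^{\leq B}(\xi \sm \Gamma(i,j))\bigr) \preceq r_i(\xi). \]
Thus $Q_i$ sums the admissible trees with root label $i$ in which the subtree
of each child of the root has at most $B$ nodes. Define formal series $M_i$ by
\begin{equation}
\label{eqn:M}
M_i(\xi) = Q_i(\xi'), \qquad \mbox{where} \quad
\xi'_l = \xi_l \exp\Bigl(t \sum_{j \in \Gamma(l)} M_j(\xi)\Bigr).
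\end{equation}
These equations determine the $M_i$ degree by degree. The solution is the
increasing limit of the iteration started at $M = 0$.

\begin{lemma}
\label{lemma:majorant}
For all $i$: (a) $r_i(\beta \xi) \preceq M_i(\xi)$;
(b) $M_i(y) \leq r_i(w)$; and (c) $M_i(y \sm U)$ is computable for any given
$U \subseteq [m]$.
\end{lemma}

\begin{proof}
(a) Define an \textit{assembly} with root label $i$ recursively. It consists
of a tree counted by $Q_i$ in which, at each node with label $l$, assemblies
with distinct root labels from $\Gamma(l)$ may be attached. Give each
attachment the weight $t$. The generating functions of finite assemblies
satisfy (\ref{eqn:M}) with $\prod_j (1 + t M_j)$ in place of the exponential,
so they are $\preceq M_i$.

Let $T$ be admissible. Visit its non-root nodes from the leaves upward.
Whenever the part still attached below a node, including that node, has more
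than $B$ nodes, cut the edge above the node. There are at most $|T|/B$ cuts,
and each resulting piece is counted by some $Q_j$. So $T$ becomes an assembly,
from which it can be recovered. The weight of this assembly is at least
$t^{|T|/B} \xi^T = (\beta \xi)^T$.

(b), (c) For $a \in [0,\delta]^m$, let $y^a$ be $y \sm U$ with its $l$th
coordinate multiplied by $e^{a_l}$ for each $l$. Let
$F_l(a) = t \sum_{j \in \Gamma(l)} Q_j(y^a)$. As $y^a \leq e^{-\delta} w$,
(\ref{eqn:load}) gives $F_l(a) \leq t \Lambda \leq \delta$. The partial
derivatives of $F_l$ are non-negative, and their sum is
\[ t \sum_{j \in \Gamma(l)} (DQ_j)(y^a) \leq
t B \sum_{j \in \Gamma(l)} r_j(w) \leq t B \Lambda \leq \frac12. \]
So $F$ is a contraction of $[0,\delta]^m$ in the maximum norm. Its iterates
from $0$ correspond to those of (\ref{eqn:M}). By monotone convergence,
$M_i(y \sm U) = Q_i(y^{a})$ for the fixed point $a$. This gives (b).

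Each $Q_j(y^a)$ is at most $B$, and apart from $y^a_j$ it is a product of at
most $m$ computable factors that are at least $1$. Hence it is computable. So
$O(\log N)$ approximate iterations of $F$, clipped to $[0,\delta]^m$, find the
fixed point to any inverse-polynomial accuracy. The map $a \mapsto Q_i(y^a)$
has Lipschitz constant at most $B^2$, and (c) follows.
\end{proof}

\subsection{Compressing the recursion}
\label{sec:compress}
A \textit{state} is a pair $s = (i,U)$ with $i \notin U$. Its
\textit{children} are the states $s_j = (j, U \cup \Gamma(i,j))$ for
$j \in \Gamma(i) \sm U$. Write $r(s;\xi) = r_i(\xi \sm U)$, so that
(\ref{eqn:rec}) reads
\begin{equation}
\label{eqn:state-rec}
r(s;\xi) = \xi_i \prod_j (1 + r(s_j;\xi)).
\end{equation}
Fix a rational complex vector $\zeta'$ with $|\zeta'_j| \leq b_j$ for all $j$,
and let $f(s) \doteq r(s;\zeta')$. We first find weights under which
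(\ref{eqn:state-rec}) does not amplify errors.

\begin{lemma}
\label{lemma:weights}
Given a state $s = (i,U)$, we can compute in time $N^{O(1)}$ rational numbers
$\bar{r}(s) \geq |f(s)|$ and $h(s) \geq |f(s)|$, with
$N^{-2} \leq h(s) \leq N$, such that
\begin{equation}
\label{eqn:super}
\sum_j \pi_j(s) \, h(s_j) \leq e^{-\delta} h(s), \qquad \mbox{where} \quad
\pi_j(s) \doteq b_i \prod_{j' \neq j} (1 + \bar{r}(s_{j'})).
\end{equation}
\end{lemma}

\begin{proof}
Compute, once and for all, rational numbers $\sigma_i$ with
$t/N \leq \sigma_i - tB M_i(y) \leq 2t/N$. By Lemma~\ref{lemma:majorant}(b)
and (\ref{eqn:load}),
\begin{equation}
\label{eqn:sigma}
\sum_{j \in \Gamma(i)} 3 \sigma_j \leq 6 t B \Lambda = \delta.
\end{equation}
The terms of degree greater than $B$ in $(Dr_i)(b^+)$ sum to at most
\[ \beta^B (Dr_i)(e^{-\delta} \beta y) \leq t B \, r_i(\beta y)
\leq t B \, M_i(y) \leq \sigma_i. \]
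The same bound then holds for these terms in $Dr(s;b^+)$ and in $r(s;b)$.
Approximate the remaining terms from above to within $\sigma_i$, and add
$2\sigma_i$. This gives numbers with
\[ \sigma_i \leq \bar{r}(s) - r(s;b) \leq 3\sigma_i, \qquad
\sigma_i \leq h(s) - Dr(s;b^+) \leq 3 \sigma_i. \]
Both are at least $r(s;b) \geq |f(s)|$, and $t/N \leq h(s) \leq B^2 + 1$.

Let $\pi_j^+ = b_i^+ \prod_{j' \neq j} (1 + r(s_{j'};b^+))$. Then
$\pi_j^+ \leq r(s;b^+)$, and (\ref{eqn:sigma}) gives
$\pi_j(s) \leq e^{\delta} e^{-2\delta} \pi_j^+$. Applying $D$ to
(\ref{eqn:state-rec}) gives
$Dr(s;b^+) = r(s;b^+) + \sum_j \pi_j^+ Dr(s_j;b^+)$. Therefore, using
(\ref{eqn:sigma}) again,
\[ \sum_j \pi_j(s) h(s_j) \leq
e^{-\delta} \Bigl(\sum_j \pi_j^+ Dr(s_j;b^+) + \delta \, r(s;b^+)\Bigr)
\leq e^{-\delta} Dr(s;b^+) \leq e^{-\delta} h(s). \qedhere \]
\end{proof}

For a non-negative measure $\mu$ on states and a complex function $g$ on its
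support, let
\[ \|g\|_{\mu}^2 \doteq \sum_s \mu(s) \, |g(s)|^2 / h(s)^2. \]
The next lemma says that it is enough to know $f$ on a small set of states.
Crucially, the error is passed on with the coefficient $1$.

\begin{lemma}
\label{lemma:compress}
Let $\mu$ be an explicitly given rational measure on states, with total mass
in $(0,1]$. We can find a measure $\mu'$ of the same mass, supported on at
most $N^{34}$ states in the support of $\mu$, with the following property.
Given any rational complex function $g$ on the support of $\mu'$, we can find
a function $g^*$ on the support of $\mu$ such that
\[ \|g^* - f\|_{\mu}^2 \leq \|g - f\|_{\mu'}^2 + N^{-10}. \]
Both steps take time polynomial in $N$ and in the length of their input.
\end{lemma}

\begin{proof}
For $s = (i,U)$ and $s' = (i',U')$ in the support of $\mu$, let
\[ \cK(s,s') = \frac{M_i(y \sm (U \cup U'))}{h(s) h(s')} \mbox{ if $i = i'$},
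\qquad \cK(s,s') = 0 \mbox{ otherwise}. \]
Write $M_i(y) = \sum_{\alpha} M_{i,\alpha}$ and
$r_i(\zeta') = \sum_{\alpha} f_{i,\alpha}$ as sums over monomials $\alpha$.
Since $|\zeta'_j| \leq \beta y_j$, Lemma~\ref{lemma:majorant}(a) gives
$|f_{i,\alpha}| \leq M_{i,\alpha}$. Given complex numbers $c_s$, let
$C_{i,\alpha}$ be the sum of $c_s/h(s)$ over those $s = (i,U)$ for which
$\alpha$ has no variable in $U$. Then
\[ \sum_s c_s \frac{f(s)}{h(s)} = \sum_{i,\alpha} f_{i,\alpha} C_{i,\alpha},
\qquad
\sum_{s,s'} c_s \overline{c_{s'}} \, \cK(s,s') =
\sum_{i,\alpha} M_{i,\alpha} |C_{i,\alpha}|^2. \]
So $\cK$ is positive semidefinite. As $\sum_i M_i(y) \leq mB \leq N^2$, the
Cauchy--Schwarz inequality gives
\begin{equation}
\label{eqn:rkhs}
\Bigl| \sum_s c_s \frac{f(s)}{h(s)} \Bigr|^2 \leq
N^2 \sum_{s,s'} c_s \overline{c_{s'}} \, \cK(s,s').
\end{equation}
By Lemma~\ref{lemma:majorant}(c), we can compute a symmetric rational matrix
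that is within $1$ of $\cK$ in operator norm. Add the identity to it, and call
the result $\cK'$. Then $\cK' - \cK$ is positive semidefinite, so
(\ref{eqn:rkhs}) holds for $\cK'$ as well. The diagonal entries of $\cK'$ are
at most $BN^4 + 2 \leq N^5$.

For the analysis, take real vectors $\varphi_s$ with
$\varphi_s^T \varphi_{s'} = \cK'(s,s')$. By (\ref{eqn:rkhs}), the assignment
$\varphi_s \mapsto f(s)/h(s)$ extends to a linear functional of norm at most
$N$. So there is a complex vector $v$ with
\[ \|v\|_2 \leq N, \qquad f(s)/h(s) = \varphi_s^T v \mbox{ for all $s$}. \]

Let $\Sigma_{\mu} = \sum_s \mu(s) \varphi_s \varphi_s^T$. Suppose we draw
$N^{34}$ states independently in proportion to $\mu$, and let $\mu'$ be their
empirical measure, scaled to the mass of $\mu$. In the Frobenius norm,
$\|\varphi_s \varphi_s^T\|_F \leq N^5$, and hence
$\E[\|\Sigma_{\mu} - \Sigma_{\mu'}\|_F^2] \leq N^{10}/N^{34}$. This squared
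norm is a quadratic form in $\mu - \mu'$ with the known coefficients
$\cK'(s,s')^2$. So the method of conditional expectations finds a $\mu'$ with
\begin{equation}
\label{eqn:cov}
\|\Sigma_{\mu} - \Sigma_{\mu'}\|_F \leq N^{-12}.
\end{equation}

Given $g$, let $v^*$ be the complex vector that minimizes
\[ G(v') = \sum_s \mu'(s) \, |\varphi_s^T v' - g(s)/h(s)|^2
+ N^{-12} \|v'\|_2^2, \]
and put $g^*(s) = h(s) \, \varphi_s^T v^*$. Explicitly,
$v^* = \sum_s c_s \varphi_s$, where the vector $(c_s)$ solves the nonsingular
rational system $(N^{-12} I + W \cK') c = W (g/h)$ on the support of $\mu'$,
with $W = {\rm diag}(\mu')$. So $g^*$ can be computed from $\cK'$.

The quadratic part of $G$ has the matrix $\Sigma_{\mu'} + N^{-12} I$, which
dominates $\Sigma_{\mu}$ by (\ref{eqn:cov}). With $\Delta = v - v^*$, we
conclude that
\[ \|g^* - f\|_{\mu}^2 = \overline{\Delta}^T \Sigma_{\mu} \Delta
\leq \overline{\Delta}^T (\Sigma_{\mu'} + N^{-12} I) \Delta
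= G(v) - G(v^*) \leq G(v) \leq \|g - f\|_{\mu'}^2 + N^{-10}. \qedhere \]
\end{proof}

\subsection{Proof of Theorem~\ref{theorem:coef}}
\label{sec:deferred}
We first show how to compute $f(s_0) = r_{i_0}(\zeta')$ to within $N^{-3}$,
for any state $s_0 = (i_0, \emptyset)$. Let $H = \lceil 10 B \ln N \rceil$.

\medskip \noindent
\textbf{Downward pass.} Let $\mu_0$ be the unit mass at $s_0$. For
$0 \leq k < H$, compress $\mu_k$ to $\mu_k'$ by Lemma~\ref{lemma:compress}.
Then form $\mu_{k+1}$ by letting each state $s$ send the mass
\[ \mu_k'(s) \cdot \pi_j(s) h(s_j)/h(s) \]
to each of its children $s_j$. Every $\mu_k$ is supported on at most $N^{35}$
states. By (\ref{eqn:super}), its mass is at most $e^{-\delta k}$. Since
$\mu_k'$ is an empirical measure times one scalar, the bit lengths grow by
only an additive polynomial per level.

\medskip \noindent
\textbf{Upward pass.} We construct functions $g_k$ on the support of $\mu_k$
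such that
\begin{equation}
\label{eqn:up}
|g_k(s)| \leq \bar{r}(s) \qquad \mbox{and} \qquad
\|g_k - f\|_{\mu_k}^2 \leq (2(H-k) + 1) N^{-10}.
\end{equation}
Take $g_H = 0$. This works because $|f| \leq h$ and $\mu_H$ has mass at most
$N^{-10}$. Given $g_{k+1}$, define
\[ g(s) = \zeta'_i \prod_j (1 + g_{k+1}(s_j)) \]
for each $s = (i,U)$ in the support of $\mu_k'$; all children of such an $s$
lie in the support of $\mu_{k+1}$. Comparing with (\ref{eqn:state-rec}) one
factor at a time, we get
$|g(s) - f(s)| \leq \sum_j \pi_j(s) |g_{k+1}(s_j) - f(s_j)|$. By the
Cauchy--Schwarz inequality and (\ref{eqn:super}),
\[ \frac{|g(s) - f(s)|^2}{h(s)^2} \leq
\sum_j \frac{\pi_j(s) h(s_j)}{h(s)} \cdot
\frac{|g_{k+1}(s_j) - f(s_j)|^2}{h(s_j)^2}. \]
Summing against $\mu_k'$ gives
$\|g - f\|_{\mu_k'} \leq \|g_{k+1} - f\|_{\mu_{k+1}}$. Now obtain $g^*$ from
Lemma~\ref{lemma:compress}, which adds at most $N^{-10}$ to the squared error.
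Project each $g^*(s)$ onto the disc of radius $\bar{r}(s)$ about $0$. This
disc contains $f(s)$, so the error does not grow. Finally, round the real and
imaginary parts toward zero to multiples of $N^{-20}$, and call the result
$g_k$. As $h \geq N^{-2}$, the rounding adds less than $N^{-10}$ to the
squared error. So (\ref{eqn:up}) holds. At $k = 0$ it gives
\[ |g_0(s_0) - f(s_0)| \leq h(s_0) \sqrt{2H + 1} \, N^{-5} \leq N^{-3}. \]

\medskip \noindent
\textbf{Extracting the coefficients.} On the closed unit disc, the function
$z \mapsto r_i(z \omega \zeta)$ has a derivative of modulus at most
$(Dr_i)(b) \leq B^2$. Apply the above with $\zeta' = z \omega \zeta$, where
$z$ is a rational point of the disc within $N^{-4}$ of an $N$th root of unity.
This evaluates the function at all $N$th roots of unity to within $2N^{-3}$.
For $1 \leq \ell \leq B'$,
\[ \frac1N \sum_{z^N = 1} z^{-\ell} \, r_i(z \omega \zeta) =
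\omega^{\ell} r_i^{[\ell]}(\zeta) +
\sum_{k \geq 1} r_i^{[\ell + kN]}(\omega \zeta). \]
The last sum has modulus at most
$e^{-\delta N} r_i(e^{\delta} b) \leq B e^{-N/B} \leq N^{-3}$. Also,
\[ \omega^{-\ell} \leq (e^8 t^{-2})^{B'/B}
\leq (\ln N)^{O(\sqrt{\ln N})} \leq N. \]
So we obtain $r_i^{[\ell]}(\zeta)$ to within $3N^{-2}$. Together with the
deletions of \S~\ref{sec:eval-prelims}, the error is at most
$4N^{-2} \leq 1/N$.

The procedure takes $N^{O(1)}$ steps and makes $N^{O(1)}$ calls to the
algorithm for $c$, each with a size parameter $N^{O(1)}$. So it runs in
polynomial time. This proves the theorem for $c + 1/2$, and completes the
induction. \qed

\section{Conclusion}
\label{sec:concl}
The method of pessimistic estimators makes the LLL constructive, up to
Shearer's criterion with a vanishing slack, once the algorithm is free to
choose the order of the variables. Several cases are not covered here:
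(i) the exact condition $ep(d+1) \leq 1$, when both the arity and the
dependency are more than polylogarithmic; (ii) asymmetric instances that need
superpolynomially small bounds $p_i$; and (iii) the lopsided LLL, where the
events containing a variable need not form a clique. For the first, it would
suffice to extend Theorem~\ref{theorem:coef} to coefficients of polynomial
order. It would also be valuable to find a parallel algorithm with the same
guarantee, or a sequential one with a modest exponent.

\begin{thebibliography}{99}

\bibitem{aoss}
N.~Anari, S.~Oveis Gharan, A.~Saberi and N.~Srivastava.
Approximating the largest root and applications to interlacing families.
In \textit{Proc.\ ACM-SIAM Symposium on Discrete Algorithms}, 2018.

\bibitem{barv}
A.~Barvinok.
\textit{Combinatorics and Complexity of Partition Functions}. Springer, 2016.

\bibitem{beck}
J.~Beck.
An algorithmic approach to the Lov\'{a}sz Local Lemma. I.
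\textit{Random Structures \& Algorithms}, 2:343--365, 1991.

\bibitem{bfps}
R.~Bissacot, R.~Fern\'{a}ndez, A.~Procacci and B.~Scoppola.
An improvement of the Lov\'{a}sz Local Lemma via cluster expansion.
\textit{Combinatorics, Probability and Computing}, 20:709--719, 2011.

\bibitem{cgh}
K.~Chandrasekaran, N.~Goyal and B.~Haeupler.
Deterministic algorithms for the Lov\'{a}sz Local Lemma.
\textit{SIAM J.\ Computing}, 42:2132--2155, 2013.

\bibitem{el}
P.~Erd\H{o}s and L.~Lov\'{a}sz.
Problems and results on 3-chromatic hypergraphs and some related questions.
In \textit{Infinite and Finite Sets}, pages 609--627. North-Holland, 1975.

\bibitem{ej}
E.~Ezeunala and H.~Jiang.
Kadison--Singer in deterministic polynomial time. arXiv:2609.17266, 2026.

\bibitem{fp}
R.~Fern\'{a}ndez and A.~Procacci.
Cluster expansion for abstract polymer models. New bounds from an old approach.
\textit{Communications in Mathematical Physics}, 274:123--140, 2007.

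\bibitem{gst}
H.~Gebauer, T.~Szab\'{o} and G.~Tardos.
The Local Lemma is asymptotically tight for SAT. \textit{J.\ ACM}, 63(5), 2016.

\bibitem{harris}
D.~G.~Harris.
Deterministic algorithms for the Lov\'{a}sz Local Lemma: simpler, more general,
and more parallel.
In \textit{Proc.\ ACM-SIAM Symposium on Discrete Algorithms}, 2022.
Full version: arXiv:1909.08065.

\bibitem{hsv}
N.~J.~A.~Harvey, P.~Srivastava and J.~Vondr\'{a}k.
Computing the independence polynomial: from the tree threshold down to the
roots. In \textit{Proc.\ ACM-SIAM Symposium on Discrete Algorithms}, 2018.
Full version: arXiv:1608.02282.

\bibitem{ks}
K.~Kolipaka and M.~Szegedy.
Moser and Tardos meet Lov\'{a}sz.
In \textit{Proc.\ ACM Symposium on Theory of Computing}, 2011.

\bibitem{mits}
O.~S.~Mishra and D.~Tsintsilidas.
Feasible proofs of the Lov\'{a}sz Local Lemma. arXiv:2612.04782, 2026.

\bibitem{mt}
R.~A.~Moser and G.~Tardos.
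A constructive proof of the general Lov\'{a}sz Local Lemma.
\textit{J.\ ACM}, 57(2), 2010.

\bibitem{ms}
R.~Munos and C.~Szepesv\'{a}ri.
Finite-time bounds for fitted value iteration.
\textit{J.\ Machine Learning Research}, 9:815--857, 2008.

\bibitem{pr}
V.~Patel and G.~Regts.
Deterministic polynomial-time approximation algorithms for partition functions
and graph polynomials. \textit{SIAM J.\ Computing}, 46:1893--1919, 2017.

\bibitem{pisier}
G.~Pisier.
Remarques sur un r\'{e}sultat non publi\'{e} de B.~Maurey.
\textit{S\'{e}minaire d'Analyse Fonctionnelle}, \'{E}cole Polytechnique,
1980--1981.

\bibitem{rag}
P.~Raghavan.
Probabilistic construction of deterministic algorithms: approximating packing
integer programs. \textit{J.\ Computer and System Sciences}, 37:130--143, 1988.

\bibitem{ss}
A.~D.~Scott and A.~D.~Sokal.
The repulsive lattice gas, the independent-set polynomial, and the Lov\'{a}sz
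Local Lemma. \textit{J.\ Statistical Physics}, 118:1151--1261, 2005.

\bibitem{shearer}
J.~B.~Shearer.
On a problem of Spencer. \textit{Combinatorica}, 5:241--245, 1985.

\bibitem{srin}
A.~Srinivasan.
An extension of the Lov\'{a}sz Local Lemma, and its applications to integer
programming. \textit{SIAM J.\ Computing}, 36:609--634, 2006.

\bibitem{weitz}
D.~Weitz.
Counting independent sets up to the tree threshold.
In \textit{Proc.\ ACM Symposium on Theory of Computing}, 2006.

\bibitem{yz}
Y.~Yin and X.~Zhang.
Deterministic approximate counting beyond bounded degree.
arXiv:2611.41741, 2026.

\end{thebibliography}

\end{document}
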